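\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}\newcommand{\cP}{\mathcal{P}}\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
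\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sym}{Sym}

\title[Hyperbolic Lagrangians and normal functions]{Hyperbolic Lagrangians in the quintic and limits of normal functions on its mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jockers--Morrison--Walcher predicted that the quintic threefold contains hyperbolic Lagrangian submanifolds, whose volumes and invariant trace fields appear in the normal functions of algebraic cycles on the mirror quintic. We show that every closed orientable $3$-manifold of Heegaard genus at most two embeds as a Maslov zero Lagrangian in the quintic, away from five hyperplanes. For any hyperbolic rational homology sphere in the complement of these hyperplanes, homological mirror symmetry then yields a cycle on the mirror family. We prove that the limit of its normal function is an explicit multiple of the complex volume of the Lagrangian. The remaining Taylor coefficients lie in the invariant trace field, and generate it when the Lagrangian is arithmetic. The volume formula comes from an identity in $K_3$, which we obtain by lifting the Calabi--Yau structure of the wrapped Fukaya category to algebraic $K$-theory.
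\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Witten~\cite{Wit} argued that Lagrangian branes in a Calabi--Yau threefold are governed by Chern--Simons theory, corrected by holomorphic disks, and that their mirrors are governed by holomorphic Chern--Simons theory. Morrison--Walcher~\cite{MW} interpreted the critical values of the latter as normal functions of algebraic cycles. The expansion of a normal function at the large complex structure limit should therefore count disks, as was confirmed for the real quintic in~\cite{PSW}.

Other cycles on the mirror quintic behave in a less familiar way. Walcher~\cite{Wal12} found that their expansions have irrational coefficients, which lie in $\Q(\sqrt{-3})$ for the van Geemen lines. Laporte--Walcher~\cite{LW} found that the constant term for these lines is given by a dilogarithm. Jockers--Morrison--Walcher proposed that both phenomena come from \emph{hyperbolic} Lagrangians in the quintic: the number field should be an invariant trace field, and the constant should be a hyperbolic volume (see~\cite{Wal18} and the account in~\cite[\S1.2]{Han}). Haney~\cite{Han0,Han} gave evidence for this by constructing a singular Lagrangian, related to the van Geemen lines, whose smooth locus is a cusped hyperbolic manifold with the expected field. Its smoothings are not hyperbolic, however, and its volume is not the predicted one. He left open whether there is any general relation of this kind. To our knowledge, no closed embedded hyperbolic Lagrangian in the quintic was known.

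In this paper we construct such Lagrangians and establish the general relation. Let $X\subset\PP^4$ be a smooth quintic, and let $H\subset X$ be the complement of five generic hyperplanes, regarded as a Weinstein manifold. The mirror family is $Y_t=[Z_t/\mu_5^3]$, where $Z_t$ is the Dwork pencil. We write $\Omega_t$ for the holomorphic volume form and $\varpi(t)$ for its holomorphic period, normalized as in \S\ref{introB}. By a theorem of Gammage--Shende~\cite{GS22}, a closed exact graded Lagrangian in $H$ with a local system $\rho$ has a mirror perfect complex $E_\rho$ on $Y_0$.

\begin{theorem}\label{main}
Infinitely many closed hyperbolic integral homology spheres embed as Lagrangians in $H$ and in $X$.

Let $L\subset H$ be any closed hyperbolic Lagrangian with $b_1(L)=0$, and let $k\subset\C$ be its invariant trace field. Let $E_{\Ad}$ and $E_1$ be the mirrors of $L$ equipped with its adjoint holonomy representation and with the trivial representation.
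\begin{enumerate}
\item[(i)] These complexes extend, uniquely to all orders in $t$, to complexes $\mathcal E_{\Ad}$ and $\mathcal E_1$ on the mirror family over an \'etale neighborhood of $t=0$ defined over $k$. The cycle
\[ C_t=\ch_2(\mathcal E_{\Ad})-3\ch_2(\mathcal E_1)\in CH^2(Z_t)_\Q \]
is homologically trivial. For very general $t$, it is not algebraically trivial.
\item[(ii)] For suitable rational $3$-chains $\Gamma_t$ with $\partial\Gamma_t=C_t$, there is a convergent expansion
\begin{equation}\label{mainformula}
\frac{1}{\varpi(t)}\int_{\Gamma_t}\Omega_t=\pm\frac{i}{\pi^2}\bigl(\Vol(L)+i\CS(L)\bigr)+\frac{1}{(2\pi i)^2}\sum_{d=1}^\infty n_d\,t^d .
\end{equation}
\item[(iii)] The coefficients $n_d$ lie in $k$ and are not all real. If $L$ is arithmetic, they generate $k$.
\end{enumerate}
\end{theorem}

Here $\Vol(L)+i\CS(L)\in\C/i\pi^2\Z$ is the complex volume. Passing from $t$ to the mirror coordinate changes neither the constant term of~\eqref{mainformula} nor the field generated by the $n_d$. The theorem combines an existence result (Theorem~\ref{heegaard}) with an identity in algebraic $K$-theory (Theorem~\ref{kthree}), which we describe in the rest of this introduction.

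\subsection{Background on the mirror quintic}\label{introB}
Set
\[ F_t=x_1x_2x_3x_4x_5-t\sum_{j=1}^5x_j^5,\qquad Z_t=\{F_t=0\}\subset\PP^4 . \]
The group scheme $G=\{\zeta\in\mu_5^5:\prod\zeta_j=1\}/\mu_5\cong\mu_5^3$ acts on $Z_t$, and $Y_t=[Z_t/G]$. Both families are defined over $\Q$. The central fiber $Z_0$ is the union of the coordinate hyperplanes $P_1,\dots,P_5$. Let
\[ \Theta=\sum_j(-1)^jx_j\,dx_1\cdots\widehat{dx_j}\cdots dx_5,\qquad \Omega_t=\frac{1}{(2\pi i)^3}\Res\frac{\Theta}{F_t}. \]
We call the integrals of $\Omega_t$ over rational $3$-cycles \emph{rational periods}. They form a $\Q$-structure on the solution space of
\begin{equation}\label{PF}
\mathcal D=\theta^4-5^5t^5(\theta+1)(\theta+2)(\theta+3)(\theta+4),\qquad\theta=t\frac{d}{dt}.
\end{equation}
One of them is $\varpi(t)=\sum_d\frac{(5d)!}{d!^5}t^{5d}$, which spans the solutions holomorphic at $0$. The integral of $\Omega_t$ over a chain bounding a family of algebraic cycles is called a \emph{truncated normal function}. It is well defined up to rational periods. We always compute it after pulling back from $Y_t$ to $Z_t$.

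\subsection{Hyperbolic Lagrangian submanifolds in the quintic}
Our Lagrangians come from Heegaard splittings.

\begin{theorem}\label{heegaard}
Every closed orientable $3$-manifold of Heegaard genus at most two embeds as an exact Maslov zero Lagrangian in $H$. It also embeds as a Maslov zero Lagrangian in every smooth quintic threefold with the Fubini--Study form.
\end{theorem}

This covers all Dehn surgeries on two-bridge knots and links. The $1/n$-surgeries on the figure-eight knot give infinitely many hyperbolic integral homology spheres. Surgeries on the Whitehead link give arithmetic rational homology spheres, such as the Weeks manifold. Degree five is the smallest possible: hypersurfaces of lower degree in $\PP^4$ are uniruled, so they contain no hyperbolic Lagrangians by a theorem of Viterbo and Eliashberg~\cite[Theorem 1.7.5]{EGH}.

We degenerate the quintic to the union of a quadric and a cubic, and place a real handlebody in each component, with boundaries on the K3 surface where the components meet. The analogy between such degenerations and Heegaard splittings goes back to Donaldson--Thomas~\cite{DT}. We show that the two handlebodies can be glued by any mapping class arising from a loop of K3 surfaces. We then exhibit a genus two surface for which every mapping class arises in this way.

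\subsection{Regulators and homological mirror symmetry}
The residue of the Milnor symbol of the torus in $\PP^4$ defines a class $\kappa\in K_3(\Coh Y_0)$. A perfect complex $E$ on $Y_0$, defined over a field $k$, therefore has an invariant
\[ \langle E\rangle=R\Gamma(Y_0,E\otimes-)_*\,\kappa\in K_3(k). \]
On the other side of the mirror, a closed oriented $3$-manifold $L$ and a representation $\rho\colon\pi_1(L)\to GL_r(k)$ determine a class $[L,\rho]\in K_3(k)_\Q$. For the holonomy of a hyperbolic manifold, this class corresponds to the Bloch invariant~\cite{NY}.

\begin{theorem}\label{kthree}
Let $L\subset H$ be a closed oriented aspherical exact Lagrangian of Maslov class zero, and let $\rho$ be a representation of $\pi_1(L)$ over a number field $k$. Then
\[ \langle E_\rho\rangle=\pm[L,\rho]\quad\text{in }K_3(k)_\Q, \]
with a sign independent of $\rho$.
\end{theorem}

The proof counts no holomorphic curves. Viterbo restriction carries $\kappa$ to $K_3$ of the group ring of $\pi_1(L)$. The Farrell--Jones isomorphism reduces the computation of this class to that of its Dennis trace, and the trace is fixed by the fact that it is a Calabi--Yau structure.

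To reach Theorem~\ref{main}, we show that the regulator of $\langle E\rangle$ is the limit of a normal function (Proposition~\ref{limit}). The principle that such limits are regulators is due to Green--Griffiths--Kerr~\cite{GGK} (see also~\cite{dA}), and toric symbols on Calabi--Yau pencils were studied by Doran--Kerr~\cite{DoK}. Calabi--Yau structures were used to study hyperbolic exact Lagrangians, in a different way, by Li~\cite{Li}.

\begin{remark}
The numbers $n_d$ are expected to be open Gromov--Witten invariants of $L$ weighted by holonomy, but we do not prove this. We use mirror symmetry only at the large volume limit and deform on the $B$-side, so we need no assumptions about the Fukaya category of the closed quintic. We also do not claim that any of our Lagrangians is mirror to a van Geemen line.
\end{remark}

\section{Heegaard splittings in the quintic threefold}

In this section we prove Theorem~\ref{heegaard}. We say that a Stein threefold with a holomorphic volume form \emph{carries} a closed $3$-manifold $M$ if $M$ embeds in it as a Maslov zero Lagrangian on which $d^c\varphi$ is exact, for some strictly plurisubharmonic function $\varphi$. The standard facts that we use about this notion, and about polynomial convexity, are collected in Appendix~\ref{app}.

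\subsection{A twisted gluing construction}
Let $\cP$ be the vector space of pairs $p=(q,c)$ of polynomials on $\C^4$ of degrees at most $2$ and $3$. We view $p$ as a map $\C^4\to\C^2$.

\begin{definition}
An \emph{admissible pair} $(p,\Sigma)$ consists of $p\in\cP$ and a closed connected surface $\Sigma\subset p^{-1}(0)$ that is totally real and polynomially convex in $\C^4$, such that $dp$ has rank two along $\Sigma$.
\end{definition}

For example, if $p$ is real, then any compact component of its real zero set along which $dp$ has rank two gives an admissible pair. A smooth path of admissible pairs determines an isotopy class of diffeomorphisms between the surfaces at its ends.

\begin{proposition}\label{gluing}
Let $(p_\pm,\Sigma_\pm)$ be admissible pairs, with $p_\pm=(q_\pm,c_\pm)$ real and $\Sigma_\pm\subset\R^4$. Suppose that $\Sigma_\pm$ are the boundaries of compact components
\[ N_-\subset\{c_-=0,\ q_-\le0\}\cap\R^4,\qquad N_+\subset\{q_+=0,\ c_+\le0\}\cap\R^4 \]
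which are handlebodies, and that $dc_-\ne0$ on $N_-$ and $dq_+\neq0$ on $N_+$. Let $\psi\colon\Sigma_-\to\Sigma_+$ be induced by a path of admissible pairs. Then some smooth affine quintic in $\C^4$ carries $M=N_-\cup_\psi N_+$.
\end{proposition}

\begin{proof}
We first realize $M$ over a path in $\cP$. We then move this path into a curve whose total space is a quintic, and finally thicken the paths to disks.

\emph{Step 1.} Let $\cP^\circ$ be the set of pairs whose homogeneous parts of degrees $2$ and $3$ cut out a smooth curve in $\PP^3$. Let $\Delta\subset\cP^\circ$ be the discriminant, where $0$ is a critical value of $p$. There is a dense Zariski open set $\mathcal U\subset\cP^\circ\setminus\Delta$ over which the finite sets
\[ B(p)=\{s\in\C:p-(0,s)\in\Delta\}\subset\C^* \]
form a covering space. Write the given path as $(\ell(t),\Sigma_t)$ for $t\in[-1,1]$, constant near the ends. The complement of $\mathcal U$ has real codimension two, and $\mathcal U$ contains a dense set of real pairs. By the implicit function theorem and Lemma~\ref{poly}(i), we may therefore assume that $\ell$ lies in $\mathcal U$.

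Define a smooth path $\gamma_0\colon[-2,2]\to\cP^\circ$ by
\[ \gamma_0(t)=\begin{cases}p_--(w(t),0)&t\le-1,\\ \ell(t)&|t|\le1,\\ p_+-(0,s(t))&t\geq1.\end{cases} \]
Here $w$ increases from $-T$ to $0$ and $s$ decreases from $0$ to $-T$. Both functions are flat at $\pm1$ and have nonzero derivative elsewhere. We take $T$ so large that $q_->-T$ on $N_-$, that $c_+>-T$ on $N_+$, and that $\gamma_0(\pm2)\notin\Delta$. We also arrange that $w$ and $s$ are affine near the finitely many times $t_j$ at which $\gamma_0$ meets $\Delta$.

Let $M_0\subset\C^4\times[-2,2]\subset\C^5$ be the set whose slice at time $t$ is, on the three intervals respectively,
\[ N_-\cap\{q_-=w(t)\},\qquad\Sigma_t,\qquad N_+\cap\{c_+=s(t)\}. \]
This is a smooth submanifold diffeomorphic to $M$. It is totally real, since a complex tangent line would be annihilated by $dt$ and would thus be tangent to $\R^4$ or to $\Sigma_t$. It is polynomially convex by Lemma~\ref{poly}(ii).

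\emph{Step 2.} For $\tau\in[0,1]$, let $\ell_\tau(t)=\ell(t-\tau(t+1))$. Choose diffeomorphisms $h_\tau$ of $\C$, starting at the identity, which carry $B(p_+)$ to $B(\ell_\tau(1))$. We may take them to be the identity near $0$ and translations near each point of $B(p_+)$. Define $\gamma_\tau$ by keeping the first piece of $\gamma_0$, and replacing the other two by $\ell_\tau(t)$ and $\ell_\tau(1)-(0,h_\tau(s(t)))$.

Every $\gamma_\tau$ meets $\Delta$ exactly at the times $t_j$. It extends as an affine map to small closed disks $D_j\subset\C$ centered at the $t_j$, with no new intersections with $\Delta$. Set $K=[-2,2]\cup\bigcup_jD_j$.

The map $\gamma_1$ has the form $p_--(w,s_1)$ with $ws_1=0$. We approximate it inside a hyperbola. Fix a small $\delta>0$ such that $h_1$ is the identity on the disk of radius $\delta$, and take $0<\epsilon\ll\delta^2$. Define $\alpha\colon K\to\C^*$ to be $w$ where $|w|\ge\delta$ and $\epsilon/s_1$ where $|s_1|\ge\delta$. In between, let it run along the real axis from $-\delta$ to $-\epsilon/\delta$. The three pieces occupy consecutive ranges of $|\alpha|$, so $\alpha$ can be taken to be a smooth embedding. The map $p_--(\alpha,\epsilon/\alpha)$ is uniformly close to $\gamma_1$. We choose $\epsilon$ so that the affine quintic
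\[ A=\{q_-c_-=\epsilon\}\subset\C^4 \]
is smooth.

Mergelyan's theorem on $K$, in its form with derivatives~\cite[Theorem 16]{FFW}, and a partition of unity in $\tau$ now give a smooth family of maps $f_\tau$, holomorphic near $K$, with the following properties:
\begin{itemize}
\item each $f_\tau$ is uniformly close to $\gamma_\tau$ on $K$;
\item $f_0$ is $C^3$-close to $\gamma_0$ on $K$;
\item $f_1=p_--(a,\epsilon/a)$, where $a$ is $C^1$-close to $\alpha$, and hence is injective near $K$.
\end{itemize}
Choose a neighborhood $D$ of $K$ that is a disk with real analytic boundary. If $D$ is thin enough, then $f_\tau(\overline D)\subset\cP^\circ$ and $f_\tau(\partial D)\cap\Delta=\emptyset$ for all $\tau$.

\emph{Step 3.} Let $W_\tau=\{(\bx,t)\in\C^4\times\overline D:f_\tau(t)(\bx)=0\}$, with its residue volume form. For each $\tau$, the small critical values of $(\bx,t)\mapsto f_\tau(t)(\bx)$ form a proper analytic subset of a ball in $\C^2$. After subtracting from $f_\tau$ a small generic path of constants that vanishes at $\tau=1$, we may thus assume that every $W_\tau$ is smooth.

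Since $f_\tau(\overline D)$ stays in a compact subset of $\cP^\circ$, all large spheres in $\C^4$ are transverse to all fibers of $W_\tau\to\overline D$. This projection is also a submersion over $\partial D$. Let $\chi$ be a Riemann map of $D$ onto the unit disk. It follows that, for large $R$ and then large $n$, the number $1$ is a regular value of
\[ |\bx/R|^{2n}+|\chi(t)|^{2n} \]
on every $W_\tau$. Add a small multiple of $|\bx|^2+|t|^2$ to this function. Its sublevel sets at level $1$ then form a smooth family of Stein domains $W'_\tau\subset W_\tau$.

We claim that $W'_0$ carries $M$. The differential of $(\bx,t)\mapsto\gamma_0(t)(\bx)$ is surjective along $M_0$. For $t\ne t_j$, its $\bx$-part is already surjective, and at $t_j$ surjectivity follows from the hypotheses on $dc_-$ and $dq_+$. Choose a right inverse along $M_0$ whose $t$-component is supported over the interiors of the $D_j$. Moving in these directions, the implicit function theorem deforms $M_0$ to a nearby submanifold $M_1\subset W_0$ lying over $K$. For large $R$ and $n$, it lies in $W'_0$. By Lemma~\ref{poly}(i) and (iii), it is an exact Lagrangian for some strictly plurisubharmonic function. The volume form is nearly real on the copy of $N_-$, and $H^1(M)\to H^1(N_-)$ is injective. So the Maslov class vanishes, which proves the claim.

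By Lemma~\ref{stein}(iii), $W'_1$ carries $M$ as well. Projection to $\C^4$ identifies the part of $W_1$ over $D$ with $\{\bx\in A:q_-(\bx)\in a(D)\}$. This is a Runge open subset of $A$, because $a(D)$ is simply connected. The interior of $W_1'$ is a sublevel set of a plurisubharmonic function on it, so it is also Runge. The two volume forms differ by a nowhere vanishing function of $t\in D$. Lemma~\ref{stein}(i) now shows that $A$ carries $M$.
\end{proof}

\subsection{A genus two surface with full monodromy}
Use coordinates $(x,y,z,v)$ on $\C^4$, and set
\[ q=x^2+y^2+z^2-1,\qquad g_*=y^2-x^3+3xz^2,\qquad c_*=v^2-g_* . \]
The region $P=\{g_*\ge0\}$ in the unit sphere $S^2$ is a pair of pants, which the plane $y=0$ cuts into two hexagons. The real zero set $\Sigma$ of $p_*=(q,c_*)$ is the double of $P$, so it has genus two. Each of $\Sigma\cap\{y=0\}$ and $\Sigma\cap\{v=0\}$ consists of three circles. These six circles form a closed chain, in which neighbors meet once and other pairs are disjoint.

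Let $\Gamma$ be the group of isotopy classes of diffeomorphisms of $\Sigma$ induced by loops of admissible pairs based at $(p_*,\Sigma)$.

\begin{proposition}\label{full}
The group $\Gamma$ contains every orientation-preserving mapping class.
\end{proposition}

We divide the proof into three lemmas.

\begin{lemma}\label{sym}
The group $\Gamma$ contains the involution $j\colon v\mapsto-v$, and an element that permutes the six circles cyclically.
\end{lemma}

\begin{proof}
The connected group $GL_4(\C)\times\C^*$ acts on admissible pairs, by changing coordinates and rescaling $c$. Hence any linear symmetry of an admissible pair is induced by a loop. This applies to $j$.

Next, replace $q$ by $q_\lambda=x^2+z^2+(1-\lambda)y^2+\lambda v^2-1$, for $0\le\lambda\le\frac12$. The real zero sets remain compact. The polynomial $c_*$ is weighted homogeneous with an isolated critical point, and its Euler vector field strictly increases $q_\lambda$ along these sets. So they give a path of admissible pairs. The same argument applies inside $\{y=0\}$ and $\{v=0\}$, so the six circles move by an isotopy. At $\lambda=\frac12$ there is a linear symmetry that exchanges $y$ with $v$ and rotates the $(x,z)$-plane by $\pi/3$. It permutes the circles cyclically.
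\end{proof}

We obtain one more involution by degenerating to a doubled cubic scroll, whose real locus is a M\"obius band. In coordinates $(x,y,u,v)$, define $p_\epsilon=(q_\epsilon,c_\epsilon)$ for $\epsilon\in\C$ by
\begin{equation}\label{peps}
\begin{aligned}
q_\epsilon&=x^2+y^2+\epsilon u^2-1,\\
c_\epsilon&=(1-x)u^2-2yuv+(1+x)v^2+\epsilon(v^2-3u^2+x).
\end{aligned}
\end{equation}

\begin{lemma}\label{realpath}
For $0<\epsilon<\frac14$, the pair $p_\epsilon$ with its real zero set is admissible, and is joined to $(p_*,\Sigma)$ by a path of admissible pairs. This path matches the three circles $\{y=0\}$ at its two ends. It identifies $j$ with the involution that exchanges the two roots $v$ of $c_\epsilon$ for fixed $(x,y,u)$.
\end{lemma}

\begin{proof}
After the rescaling $z=\sqrt\epsilon\,u$, we work with real pairs $(q,c)$ of the form
\[ c=av^2-2\delta yzv-g,\qquad g=g_0(x)+g_1(x)z^2 . \]
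Here $\delta$ is a constant, $a(x)$ is affine and positive on $[-1,1]$, $\deg g_0\le3$, and $\deg g_1\le1$. Put
\[ \Phi=\delta^2y^2z^2+ag,\qquad\text{so that}\qquad ac=(av-\delta yz)^2-\Phi . \]
If $0$ is a regular value of $\Phi|_{S^2}$, then the real zero set of $(q,c)$ is cut out transversely and is the double of $\{\Phi\ge0\}$.

On $S^2$, we regard $\Phi$ as a function of $x$ and $z^2$. It is concave in $z^2$. It equals $ag_0$ where $z=0$, and it equals $ah$ where $y=0$, with $h=g_0+(1-x^2)g_1$. Regularity therefore follows from two conditions:
\begin{enumerate}
\item[(a)] $g_0(-1)>0>g_0(1)$, the polynomial $g_0$ has exactly one root $x_0$ in $[-1,1]$, this root is simple, and $h$ has three roots $r_1<r_2<r_3$ in $(-1,1)$;
\item[(b)] $\Phi$ and $\partial\Phi/\partial(z^2)$ have no common zero with $yz\neq0$.
\end{enumerate}
Along any path satisfying (a) and (b), the covering involution and the three circles $\{y=0\}$ vary smoothly. We construct such a path in three stages.

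First, subtract $\epsilon x_0$ from $c_\epsilon$, and increase $x_0$ from $0$ to $x_1=\sqrt{1-\epsilon}$. With $U=u^2=z^2/\epsilon$, we have $a=1+x+\epsilon$ and
\[ g=-(1-x)U+\epsilon(3U+x_0-x). \]
Using $y^2=1-x^2-\epsilon U$, we find
\begin{equation}\label{Phi}
\Phi/\epsilon=-U^2+bU+a(x_0-x),\qquad b=3a-1+x .
\end{equation}
Here $g_0=\epsilon(x_0-x)$. The values of $h$ at $-1,0,x_1,1$ have signs $+,-,+,-$, because
\[ h(0)=3+\epsilon x_0-1/\epsilon<0,\qquad h(x_1)=\epsilon(3+x_0-x_1)-(1-x_1)>0 . \]
This gives (a), and shows that $r_2<x_1<r_3$. A failure of (b) would require $b^2=4a(x-x_0)$, and hence $x\geq0$. But then $b\ge2a$ and $a>x$, which is a contradiction.

Second, keep $x_0=x_1$, keep $a$ and $g$ fixed, and decrease $\delta$ to $0$. Condition (a) is unaffected. If $x<r_3$, then one of $g_0(x)$ and $h(x)$ is positive, so (b) holds by concavity. If $x\geq r_3$, then $U<1$ and $b>2$. The function~\eqref{Phi} is then strictly increasing in $U$, and is nonpositive at the endpoint $y=0$. So it is negative where $yz\ne0$, and decreasing $\delta$ only decreases it.

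Third, keep $\delta=0$ and deform $a$ to $1$. Condition (b) now follows from $h(x_0)\ne0$. The set of $g$ satisfying (a) and $r_2<x_0<r_3$ is connected. Indeed, the possible pairs $(h,x_0)$ form a connected set. Given such a pair, $g_0/(x_0-x)$ can be any polynomial of degree at most two that is positive on $[-1,1]$ and has prescribed positive values at $\pm1$. These polynomials form a convex set containing the affine one. On $S^2$, the function $g_*$ has $g_0=1-x^2-x^3$ and $h=3x-4x^3$, so it satisfies (a) with $r_2=0<x_0<\sqrt3/2=r_3$. We can thus deform $g$ to $g_*|_{S^2}$, and then add a multiple of $q$ to reach $c_*$.
\end{proof}

\begin{lemma}\label{twist}
The group $\Gamma$ contains the Dehn twist about one of the circles $\{y=0\}$.
\end{lemma}

\begin{proof}
We let $\epsilon$ travel once around $0$ in~\eqref{peps}. Write $\epsilon=\eta^2$, and parametrize the quadric $q_\epsilon=0$ by
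\begin{gather*}
u=r\cos\theta-\eta m\sin\theta,\qquad v=r\sin\theta+\eta m\cos\theta,\\
(x,y)=\varrho\,(\cos2\theta,\sin2\theta),\qquad\varrho=\sqrt{1-\eta^2u^2}.
\end{gather*}
Here $(\theta,r,m)$ is identified with $(\theta+\pi,-r,-m)$. In these coordinates, $c_\epsilon/\eta^2$ becomes
\[ E_\eta=(1+\varrho)m^2+\frac{u^2r^2}{1+\varrho}+v^2-3u^2+x, \]
which is holomorphic at $\eta=0$. With $C=\cos^2\theta$, we have
\[ E_0=2m^2+\tfrac12Cr^4+(1-4C)r^2+2C-1 . \]
The real zero set $\Sigma_0$ of $E_0$ is compact. It is also cut out transversely. This is clear where $m\ne0$, and where $m=r=0$ it follows from $2C-1=\cos2\theta$. Where $m=0\neq r$, it holds because the discriminant of $E_0$ as a polynomial in $r^2$ is $12C^2-6C+1>0$.

For small $\eta\in\C^*$, push $\Sigma_0$ into $\{E_\eta=0\}$ along its complexified normal lines. This gives maps $e_\eta\colon\Sigma_0\to p_{\eta^2}^{-1}(0)$, which are real when $\eta$ is real. If $\iota$ denotes the involution $m\mapsto-m$ of $\Sigma_0$, then
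\begin{equation}\label{flip}
e_{-\eta}=e_\eta\circ\iota .
\end{equation}
Compose $e_\eta$ with the polynomial embedding
\[ \C^4\to\C^6,\qquad (x,y,u,v)\mapsto\Bigl(x,y,u,v,\frac{(1+x)v-yu}{\eta},\frac{yv-(1-x)u}{\eta}\Bigr). \]
As $\eta\to0$, the composition converges smoothly to
\[ (\cos2\theta,\ \sin2\theta,\ r\cos\theta,\ r\sin\theta,\ 2m\cos\theta,\ 2m\sin\theta), \]
which embeds $\Sigma_0$ in $\R^6$. By Lemma~\ref{poly}(i), $e_\eta$ is a totally real embedding with polynomially convex image. For real $\eta$, this image is the whole real zero set of $p_\epsilon$, since that set is a connected surface by Lemma~\ref{realpath}. Let $\eta$ run along a small half circle. By~\eqref{flip}, we obtain $\iota\in\Gamma$.

It remains to compute $\iota j$ for small real $\eta$. The involution $j$ preserves $\theta$ and $u$, and it changes $v$ by
\[ -2\,\frac{(1+x+\epsilon)v-yu}{1+x+\epsilon}=-\frac{2\eta m}{\cos\theta}+O(\eta^2). \]
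The estimate holds, with derivatives, on compact sets where $\cos\theta\ne0$. So $j$ converges smoothly to $\iota$ outside a thin annulus $|\theta-\pi/2|<\beta$.

Inside this annulus, the slices $\theta=\mathrm{const}$ are strictly convex ovals close to $r^2+2m^2=1$. On each oval, $j$ exchanges points with the same value of the linear function $u=r\cos\theta-\eta m\sin\theta$. It fixes the point $o(\theta)$ where $u$ is maximal. As $\theta$ crosses the annulus, the covector $(\cos\theta,-\eta\sin\theta)$ turns through almost $\pi$. Hence $o(\theta)$ moves halfway around the oval, while $\iota j(o(\theta))=\iota(o(\theta))$ moves halfway around in the opposite direction. Thus $\iota j$ makes one full turn across the annulus. It is therefore isotopic to a left or right Dehn twist about the circle $\theta=\pi/2$, on which $y=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{full}]
By Lemmas~\ref{sym} and~\ref{twist}, $\Gamma$ contains the Dehn twists about all six circles. Any five consecutive ones are Lickorish's generators of the genus two mapping class group.
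\end{proof}

\begin{proof}[Proof of Theorem~\ref{heegaard}]
Take $p_+=p_*$. Then $N_+=\{q=0,\ v^2\le g_*\}$ is a thickening of $P$, so it is a genus two handlebody. Take $p_-=(q,c_*-\lambda q)$ with $\lambda$ large, so that
\[ N_-=\{v^2=g_*+\lambda q,\ q\le0\}. \]
The function $g_*+\lambda q$ is negative on the ball of radius $\frac12$ in $\R^3$, and has positive radial derivative between radii $\frac12$ and $1$. Radial projection is therefore a diffeomorphism $N_-\to N_+$. Both handlebodies have boundary $\Sigma$, and the segment from $p_-$ to $p_+$ gives a path of admissible pairs. By Propositions~\ref{gluing} and~\ref{full}, any $M$ of Heegaard genus at most two is carried by a smooth affine quintic $A$.

By Lemma~\ref{stein}(iv), we may assume that the closure $X$ of $A$ is smooth and transverse to the hyperplane at infinity. Lemma~\ref{stein}(ii), applied to $\log(1+|\bx|^2)$, embeds $M$ in $X$ with the Fubini--Study form. All smooth quintics are symplectomorphic, so this proves the second assertion.

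Now choose a ball in $\C^4$ containing $M$, and four generic affine hyperplanes missing this ball. Let $H$ be their complement in $A$. The part of $A$ inside the ball is Runge in $H$, so $H$ carries $M$. All generic choices of $H$ are Liouville deformation equivalent, which proves the first assertion.
\end{proof}

\section{Mirrors to flat bundles}

In this section we prove Theorem~\ref{kthree}. Throughout, $L\subset H$ is a closed connected oriented aspherical exact Lagrangian of Maslov class zero, and $\Pi=\pi_1(L)$. We fix a grading and a spin structure on $L$.

\subsection{Background on the wrapped Fukaya category}
Let $\W(H;R)$ be the split-closed derived wrapped Fukaya category with coefficients in $R$, graded by the holomorphic volume form of $X$. We write $\Coh$ for the bounded derived dg category of coherent sheaves. We use the following known results.

\begin{enumerate}
\item[(W1)] There is a Viterbo restriction functor~\cite{AS,GPS2,Abo}
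\[ V_L\colon\W(H;\Z)\to\W(T^*L;\Z)\simeq\Perf\Z\Pi . \]
Over any field, it is a homological epimorphism~\cite[Theorem 1.8]{Syl}. This means that pullback of modules is fully faithful, or equivalently that induction takes the diagonal bimodule to the diagonal bimodule.

\item[(W2)] Over any field $\F$, the category $\W(H;\F)$ is smooth, and the open-closed map identifies $HH_3(\W(H;\F))$ with $SH^0(H;\F)$. The class corresponding to the unit is nondegenerate, meaning that it is a weak smooth Calabi--Yau structure~\cite{Gan,CDGG,GPS2}.

\item[(W3)] $SH^0(H;\F)$ is spanned by the unit. This follows from the spectral sequence of~\cite[Theorem 1.1]{GP}. Indeed, the volume form has no zeros or poles on $X\setminus H$, so all generators other than those of $H^*(H)$ have degree at least two.

\item[(W4)] There is an equivalence $\W(H;\Q)\simeq\Coh(Y_0)$. Moreover, the skeleton of $H$ contains an exact graded torus $T$, corresponding to a ray of the fan, for which $V_T$ is identified with restriction to the open orbit $O\cong\mathbb G_m^3$ of the component $[P_5/G]$.
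\end{enumerate}

The equivalence in (W4) is the main theorem of~\cite{GS22}; see also~\cite{Zho} and~\cite[Example 6.20]{GPS3}. Its compatibility with Viterbo restriction is proved in~\cite{GS23}. For ground fields other than $\C$, see~\cite[\S1.6]{GHHPS} and~\cite{She}. We use (W4) to regard $V_L$ as a functor on $\Coh(Y_0)$.

Let $\rho\colon\Pi\to GL_r(k)$ be a representation over a number field. The brane $(L,\rho)$ defines the module
\[ \mathcal K\mapsto V_L(\mathcal K)\otimes_{k\Pi}k^r \]
over $\Coh(Y_{0,k})$. This module takes perfect values and the category is smooth, so it is isomorphic to $R\mathrm{Hom}(E',-)$ for some $E'\in\Coh(Y_{0,k})$. Evaluating on skyscraper sheaves shows that $E'$ is perfect.

\begin{definition}
The \emph{mirror} of $(L,\rho)$ is the dual $E_\rho$ of $E'$. It is characterized by a natural isomorphism
\begin{equation}\label{mirror}
R\Gamma(Y_{0,k},E_\rho\otimes\mathcal K)\cong V_L(\mathcal K)\otimes_{k\Pi}k^r .
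\end{equation}
\end{definition}

Full faithfulness in (W1) gives
\begin{equation}\label{ext}
\Ext^*(E_\rho,E_\rho)\cong H^*(L;\End\rho).
\end{equation}

The group $HH_3(\Z\Pi)$ is the direct sum of the third homology groups of the centralizers in $\Pi$, one for each conjugacy class. Each summand is $H_3$ of a cover of $L$, so $HH_3(\Z\Pi)$ is free abelian. The summand of the identity is generated by the fundamental class $[L]$.

\begin{lemma}\label{primitive}
The group $HH_3(\W(H;\Z))$ is infinite cyclic modulo torsion. If $\sigma$ is a generator modulo torsion, then $V_L(\sigma)\in HH_3(\Z\Pi)$ is primitive for every $L$.
\end{lemma}

\begin{proof}
Work first over a field $\F$, and write $\mathcal A=\W(H;\F)$. A class in $HH_3(\mathcal A)$ is a bimodule map $\mathcal A^![3]\to\mathcal A$ from the shifted dual of the diagonal. The class is nondegenerate when this map is an isomorphism. By (W1), induction along $V_L$ takes $\mathcal A$ to $\F\Pi$. It commutes with duals of perfect bimodules, and it realizes the map $V_L$ on Hochschild homology (cf.~\cite{BD}). So $V_L$ takes nondegenerate classes to nondegenerate classes, which are nonzero. By (W2) and (W3), $HH_3(\mathcal A)$ is a line on which $V_L$ is injective.

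The case $\F=\Q$ shows that $HH_3(\W(H;\Z))$ modulo torsion has rank one and embeds in the free abelian group $HH_3(\Z\Pi)$. Hence it is infinite cyclic. For any prime $p$, the class $\sigma$ is not divisible by $p$, so its image in $HH_3(\W(H;\F_p))$ is nonzero. The case $\F=\F_p$ shows that $V_L(\sigma)$ is not divisible by $p$.
\end{proof}

\subsection{A fundamental class in algebraic $K$-theory}
Let $\kappa_Z\in K_3(\Coh Z_0)$ be the image of the symbol
\[ \Bigl\{\frac{x_1}{x_4},\frac{x_2}{x_4},\frac{x_3}{x_4},\frac{x_5}{x_4}\Bigr\}\in K_4(\PP^4_\Q\setminus Z_0) \]
under the boundary map of the localization sequence. Let $\kappa\in K_3(\Coh Y_0)$ be its pushforward along $Z_0\to Y_0$. For a perfect complex $E$ on $Z_0$, set $\langle E\rangle=R\Gamma(Z_0,E\otimes-)_*\kappa_Z$. By the projection formula, a complex on $Y_0$ and its pullback to $Z_0$ have the same invariant.

\begin{lemma}\label{trace}
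The Dennis trace of $\kappa$ is $\pm\sigma$ in $HH_3(\W(H;\Q))$.
\end{lemma}

\begin{proof}
The open torus of $P_5$ has coordinates $v_i=x_i/x_4$ for $i=1,2,3$, and $\kappa_Z$ restricts on it to $\pm\{v_1,v_2,v_3\}$. Its quotient $O$ has coordinates $y_i=v_i^5$. Push forward one coordinate at a time. The norm of $v_i$ is $y_i$, so the projection formula gives $\kappa|_O=\pm\{y_1,y_2,y_3\}$. By (W4),
\[ V_T(\tr\kappa)=\pm\, d\log y_1\wedge d\log y_2\wedge d\log y_3=\pm[T]. \]
Now $\tr\kappa$ is a rational multiple of $\sigma$, and both $[T]$ and $V_T(\sigma)$ are primitive. So the multiple is $\pm1$.
\end{proof}

The Farrell--Jones conjecture is known for $\Pi$. This is due to Bartels--L\"uck--Reich~\cite{BLR} when $L$ is hyperbolic, and follows from~\cite{BFL,Weg} in general. Since $\Pi$ is torsion free, it says that the assembly map
\begin{equation}\label{FJ}
H_n(L;\mathbf K(k))\to K_n(k\Pi)
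\end{equation}
is an isomorphism for every field $k$ and every $n$. A representation $\rho$ induces a map $\rho_*\colon K_*(\Q\Pi)\to K_*(k)$. By definition, $[L,\rho]$ is the image of $[L]\in H_3(L;K_0(\Q)_\Q)$ under assembly followed by $\rho_*$.

\begin{proof}[Proof of Theorem~\ref{kthree}]
The groups $K_2(\Q)$ and $K_3(\Q)$ are torsion, so~\eqref{FJ} gives
\[ K_3(\Q\Pi)_\Q=H_3(L;\Q)\oplus\bigl(H_2(L;\Q)\otimes K_1(\Q)\bigr). \]
Write $V_L(\kappa)=c[L]+\beta$ in this decomposition. On the first summand, the Dennis trace is the standard inclusion into $HH_3(\Q\Pi)$. It kills the second summand, since it is $K_*(\Q)$-linear and $HH_1(\Q)=0$. By Lemma~\ref{trace}, we get $c[L]=\pm V_L(\sigma)$. By Lemma~\ref{primitive}, $c=\pm1$.

The class $\rho_*\beta$ is a sum of products of elements of $K_2(k)_\Q$ and $K_1(\Q)$. It vanishes because $K_2$ of a number field is torsion. Therefore~\eqref{mirror} gives
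\[ \langle E_\rho\rangle=\rho_*V_L(\kappa)=\pm[L,\rho].\qedhere \]
\end{proof}

\begin{lemma}\label{numtriv}
If $\rho$ has rank $r$, then $[E_\rho]-r[E_1]$ pulls back to zero in $K_0(P_i)$ for each $i$.
\end{lemma}

\begin{proof}
By~\eqref{FJ}, the group $K_0(k\Pi)$ is generated by the free module. So~\eqref{mirror} gives $\chi(E_\rho\otimes\mathcal K)=r\chi(E_1\otimes\mathcal K)$ for all $\mathcal K$. Apply this to the pushforwards of the sheaves $\mathcal O_{P_i}(n)$. The Euler pairing on $K_0(\PP^3)$ is perfect, so the claim follows.
\end{proof}

\section{Regulators and limits of normal functions}

In this section we work over $\C$. Let
\[ \reg\colon K_3(\C)\to H^1_{\mathcal D}(\mathrm{pt},\Q(2))\cong\C/\Q \]
be the Beilinson regulator divided by $(2\pi i)^2$. Let $(S,0)\to(\mathbb A^1,0)$ be a connected affine \'etale neighborhood, and let $\mathcal Z\to S$ be the pullback of the Dwork pencil. The next result is a form of the limit formulas of~\cite{GGK,dA}. We include a proof because we need its expression in terms of $\kappa$.

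\begin{proposition}\label{limit}
Let $\xi\in K_0(\mathcal Z)$ restrict to zero on every component of $Z_0$. Then $\ch_2(\xi_t)$ is homologically trivial. Its truncated normal function has a branch $\nu(t)=\int_{\Gamma_t}\Omega_t$ that extends holomorphically across $t=0$, and
\[ \nu(0)=\pm\reg\langle\xi_0\rangle\quad\text{in }\C/\Q . \]
\end{proposition}

We begin with some preparation. The complement of $Z_0$ in $\PP^4$ is a torus, and the resulting long exact sequence gives
\begin{equation}\label{homZ}
H_1(Z_0)=0,\qquad H_3(Z_0)=\Q(0),\qquad H_5(Z_0)=\Q(2)^6 .
\end{equation}
The group $H_3(Z_0)$ is generated by the boundary $\Lambda$ of the positive real simplex in $\PP^4$.

Every vector bundle on $\mathcal Z$ becomes globally generated after a twist. Hence $\xi=g^*\eta$ for some $\eta\in K_0(\mathbb G)$ and some $g\colon\mathcal Z\to\mathbb G$, where $\mathbb G$ is a product of $\PP^4$ with Grassmannians. We take the first component of $g$ to be the projection to $\PP^4$, so that $g$ embeds every fiber $Z_t$.

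The class $\ch(\eta)\in H^*(\mathbb G;\Q)$ vanishes on the normalization of $Z_0$. The kernel of restriction from $H^n(Z_0)$ to the normalization has weights less than $n$, while $H^n(\mathbb G)$ is pure of weight $n$. So $\ch(\eta)$ vanishes on $Z_0$. It then vanishes on a neighborhood of $Z_0$, and hence on the nearby fibers.

Put $h=\ch_2(\eta)$. For small $t$, including $t=0$, choose lifts $h_\Q\in H^4(\mathbb G,Z_t;\Q)$ and $h_F\in F^2H^4(\mathbb G,Z_t;\C)$ of $h$. Their difference is the class of an extension of mixed Hodge structures:
\[ e_t=h_\Q-h_F\in\frac{H^3(Z_t;\C)}{F^2+H^3(Z_t;\Q)} . \]
For $t\neq0$, this is the restriction to $Z_t$ of the Deligne class of $h$. Up to sign, it is thus the Abel--Jacobi invariant of $\ch_2(\xi_t)$. For $t=0$, it is determined by $e_0(\Lambda)\in\C/\Q$.

\begin{lemma}\label{RR}
We have $\reg\langle\xi_0\rangle=\pm e_0(\Lambda)$.
\end{lemma}

\begin{proof}
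We use Chern characters with supports and the Riemann--Roch theorem in Deligne cohomology~\cite{Gil,Jan88}. Let $N=\dim\mathbb G$, and view $\kappa_Z$ as a class in $K_3(\mathbb G)$ with support in $Z_0$. Then $\langle\xi_0\rangle$ is the pushforward of $\eta\cdot\kappa_Z$ to a point. Therefore
\[ \reg\langle\xi_0\rangle=\sum_j\int_{\mathbb G}\ch_j(\eta)\cup\tau_j , \]
where $\tau_j\in H^{2N-2j+1}_{\mathcal D,Z_0}(\mathbb G,\Q(N-j+2))$ are the components of $\ch(\kappa_Z)\td(\mathbb G)$.

The Betti part of $\tau_j$ is a rational class in $F^0$ of $H_{2j-1}(Z_0)(2-j)$. By~\eqref{homZ}, it vanishes unless $j=2$. For $j\ne2$, the class $\tau_j$ thus comes from $H_{2j}(Z_0;\C)$. Its product with $\ch_j(\eta)$ is then computed in Betti cohomology, and is zero because $\ch(\eta)$ vanishes on $Z_0$.

Consider $j=2$. On the open torus of $P_5$, the class $\kappa_Z$ is $\pm\{v_1,v_2,v_3\}$. Its Betti Chern character is the class of $\pm\bigwedge_id\log v_i$, which is Poincar\'e dual to the positive real locus. So the Betti part of $\tau_2$ is $\pm\Lambda$. It follows (cf.~\cite[\S9]{Jan90}) that the image of $\tau_2$ in $H_4(\mathbb G;\C/\Q)$, modulo $H_4(Z_0;\C)$, is up to sign the class of the extension
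\[ 0\to H_4(\mathbb G)/H_4(Z_0)\to H_4(\mathbb G,Z_0)\to H_3(Z_0)\to0 . \]
The pushout of this extension along $h$ is dual to the extension defining $e_0$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
Represent $h$ by a closed $(2,2)$-form $\phi$. Extend $g$ smoothly to a neighborhood $U$ of $Z_0$ in $\PP^4\times S$ that deformation retracts to $Z_0$. Since $g^*h=0$, there is a smooth $3$-form $\gamma$ on $U$ such that $d\gamma=g^*\phi$ and $(\phi,\gamma)$ represents a rational class in the relative cohomology of $g$. We use the restrictions of $(\phi,\gamma)$ as the lifts $h_\Q$ for all small $t$.

The lift $h_F$ is represented by $(\phi,\beta_t)$, where $\beta_t$ is a form of type $(3,0)+(2,1)$ on $Z_t$. This also holds for $t=0$, because the cohomology of the normal crossings divisor $Z_0$ and its Hodge filtration are computed by restrictions of smooth forms on $\PP^4$. Define
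\[ \nu(t)=\int_{Z_t}(\gamma-\beta_t)\wedge\Omega_t=\int_{Z_t}\gamma\wedge\Omega_t , \]
where the second equality holds by type. For $t\ne0$, this pairs $\Omega_t$ with a lift of $e_t$. So it is a branch of the truncated normal function, up to an overall sign that we absorb into $\nu$. The form $\gamma\wedge\Omega_t\wedge dt$ is closed on the union of the smooth fibers, again by type. Integrating it over the fibers shows that $\nu$ is holomorphic for $t\neq0$.

For any smooth $3$-form $\alpha$ on $\PP^4$ and all small $t$, including $t=0$, the residue formula gives
\begin{equation}\label{res}
\int_{Z_t}\alpha\wedge\Omega_t=\pm\frac{1}{(2\pi i)^4}\int_{\PP^4}d\alpha\wedge\frac{\Theta}{F_t}.
\end{equation}
The log canonical threshold of $F_0$ is $1$. By~\cite[Main Theorem 0.2]{DeK}, it follows that $1/F_t\to1/F_0$ in $L^1_{\mathrm{loc}}$. Applying~\eqref{res} to a cutoff of $\gamma$, we see that $\nu$ is continuous at $0$. Hence it is holomorphic there.

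Finally, \eqref{res} shows that integration against $\Omega_0$ defines a functional on the line $H^3(Z_0;\C)$. This functional agrees up to sign with evaluation on $\Lambda$, as one checks on a closed form with compact support in the open torus of $P_5$. Therefore $\nu(0)=\pm e_0(\Lambda)$ modulo $\Q$, and Lemma~\ref{RR} completes the proof.
\end{proof}

\section{Hyperbolic volumes and relative period integrals}

We need three standard facts about a closed orientable hyperbolic $3$-manifold $L$ with invariant trace field $k$.

First, the adjoint holonomy representation is defined over $k$. It is the action by conjugation on the trace zero elements of the invariant quaternion algebra~\cite[Ch.~3]{MR}.

Second, $H^1(L;\Sym^2\C^2)$ and $H^1(L;\Sym^4\C^2)$ vanish~\cite{Rag}.

Third, the regulator computes the Cheeger--Simons class of a flat bundle~\cite{DHZ,NY}. For a lift of the holonomy to $SL_2(\C)$, its value is $\pm i(\Vol+i\CS)/4\pi^2$. Passing to the adjoint representation multiplies this by $4$~\cite{GTZ}. Thus
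\begin{equation}\label{CS}
\reg[L,\Ad]=\pm\frac{i}{\pi^2}\bigl(\Vol(L)+i\CS(L)\bigr)\quad\text{in }\C/\Q .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
The existence statement follows from Theorem~\ref{heegaard}, applied to the $1/n$-surgeries on the figure-eight knot. Now let $L\subset H$ be hyperbolic with $b_1(L)=0$. Then $L$ is orientable, exact, and of Maslov class zero.

\emph{The cycle.} Over $\C$, we have $\End(\Ad)=\C\oplus\Sym^2\C^2\oplus\Sym^4\C^2$. By~\eqref{ext} and Poincar\'e duality, both $E_{\Ad}$ and $E_1$ have $\Ext^1=\Ext^2=0$. They therefore lift uniquely over each $k[t]/t^n$~\cite[\S3]{Lie}. By Grothendieck existence for perfect complexes on proper stacks~\cite{HLP}, they lift over $k[[t]]$. These lifts descend to a finitely generated $k[t]$-algebra. Artin approximation then gives complexes $\mathcal E_{\Ad}$ and $\mathcal E_1$ over an \'etale neighborhood $(S,0)$ with residue field $k$.

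Let $\xi\in K_0(\mathcal Z)$ be the pullback of $[\mathcal E_{\Ad}]-3[\mathcal E_1]$. By Lemma~\ref{numtriv}, Proposition~\ref{limit} applies to $\xi$. In particular, $C_t$ is homologically trivial.

\emph{The constant term.} The class $[L,1]$ is zero. Proposition~\ref{limit} and Theorem~\ref{kthree} therefore give
\[ \nu(0)=\pm\reg\langle\xi_0\rangle=\pm\reg[L,\Ad]\quad\text{in }\C/\Q . \]
We may add any rational multiple of $\varpi$ to $\nu$ by changing $\Gamma_t$. Together with~\eqref{CS}, this proves (ii). In particular, $\nu(0)$ is not real.

\emph{Algebraic equivalence.} Suppose that $C_t$ is algebraically trivial. Then it bounds a rational chain supported on an algebraic surface, and $\Omega_t$ integrates to zero over such a chain. So $\nu(t)$ is the value of a rational period. If this happens at uncountably many points of $S$, then $\nu$ is identically a rational period. Being holomorphic at $0$, it is then a rational multiple of $\varpi$. This contradicts $\nu(0)\notin\R$, and completes the proof of (i).

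\emph{The field of coefficients.} We use the inhomogeneous Picard--Fuchs equation, as in~\cite{MW,SVW}. Over the smooth fibers, the algebraic de Rham class $(2\pi i)^2\ch_2(\xi)$ is defined over $k$, lies in $F^2$, and vanishes on each fiber. It is therefore represented by $\delta\,dt/t$, where $\delta$ is an algebraic section over $k$ of the bundle of relative de Rham cohomology in degree three. This class is the infinitesimal invariant of the normal function (cf.~\cite[Ch.~7]{Voi}). That is, a suitable local lift $\widetilde\nu$ of the normal function satisfies $\nabla_\theta\widetilde\nu=\pm(2\pi i)^{-2}\delta$.

Apply $\mathcal D$ to $\nu=\int\widetilde\nu\wedge\Omega$. Since $\mathcal D$ annihilates the class of $\Omega$, the result is $(2\pi i)^{-2}$ times a $\Q[t]$-linear combination of the pairings $\int\nabla_\theta^a\delta\wedge\nabla_\theta^b\Omega$. With our normalization of $\Omega$, these pairings lie in $k(S)$. Hence the power series
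\[ y=(2\pi i)^2\bigl(\nu-\nu(0)\varpi\bigr) \]
satisfies $y(0)=0$ and $\mathcal Dy\in k[[t]]$. Solving recursively with~\eqref{PF} gives $y\in k[[t]]$. So every $n_d$ lies in $k$.

Suppose that every $n_d$ is real. The function $\overline{\nu(\bar t)}$ is, up to sign, a truncated normal function of the complex conjugate cycle. It follows that
\[ \nu(t)-\overline{\nu(\bar t)}=b\,\varpi(t),\qquad b=2i\operatorname{Im}\nu(0)\notin\Q, \]
is a truncated normal function of a family of cycles over a curve dominating $\mathbb A^1$. Analytic continuation around loops in this curve changes it by rational periods. These loops give a finite index subgroup of the monodromy group of $\mathcal D$. That group is Zariski dense in $Sp_4$~\cite{BH}, so one of these loops takes $\varpi$ to some $\varpi'\ne\varpi$. Then $\varpi'-\varpi$ and $b(\varpi'-\varpi)$ are both nonzero rational periods. This forces $b\in\Q$, a contradiction.

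Finally, if $L$ is arithmetic, then $k$ has exactly one complex place~\cite[Ch.~8]{MR}. Every proper subfield of $k$ is then totally real, so the $n_d$ generate $k$. This proves (iii).
\end{proof}

\appendix
\section{Background on polynomial convexity and Stein structures}\label{app}

Recall that every compact subset of $\R^n$ is polynomially convex in $\C^n$.

\begin{lemma}\label{poly}
\leavevmode
\begin{enumerate}
\item[(i)] A $C^2$-small perturbation of a compact, totally real, polynomially convex submanifold of $\C^n$ has the same properties.
\item[(ii)] A compact subset of $\C^n\times\R\subset\C^{n+1}$ is polynomially convex if all of its slices over $\R$ are.
\item[(iii)] If $M\subset\C^n$ is a closed, totally real, polynomially convex submanifold, then there is a strictly plurisubharmonic function on $\C^n$ whose differential vanishes along $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
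For (i), see~\cite{LoW}. Part (ii) is a case of~\cite[Theorem 1.2.16]{Sto}. For (iii), \cite[Theorem 1.3.8]{Sto} gives a smooth nonnegative plurisubharmonic function that vanishes exactly on $M$ and is strictly plurisubharmonic off $M$. The squared distance to $M$ is strictly plurisubharmonic near $M$. Add a small multiple of a cutoff of it.
\end{proof}

In the next lemma, all manifolds are Stein threefolds with holomorphic volume forms.

\begin{lemma}\label{stein}
\leavevmode
\begin{enumerate}
\item[(i)] If a Runge open subset $U\subset W$ carries $M$, then so does $W$, using an exhausting function.
\item[(ii)] If $W$ carries $M$, then it does so using any prescribed strictly plurisubharmonic exhaustion.
\item[(iii)] If one member of a smooth path of compact Stein domains carries $M$, then all members do.
\item[(iv)] If a smooth affine hypersurface in $\C^4$ carries $M$, then so do all nearby smooth hypersurfaces.
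\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\varphi$ be the given function on $U$. The holomorphic hull of $M$ in $W$ is a compact subset of $U$. So $W$ has a smooth plurisubharmonic exhaustion $\psi\ge0$ that vanishes near $M$ and is strictly plurisubharmonic outside a compact set $K\subset U$. Take $\chi\varphi+C\psi$, where $\chi$ is a cutoff supported in $U$ and equal to $1$ near $K$, and $C$ is large.

(ii) and (iii) Changing the exhaustion, or deforming the domain, gives a Liouville homotopy. After completion, such a homotopy is induced by a diffeotopy up to exact forms~\cite[Propositions 11.8 and 11.22]{CE}. This preserves exact Lagrangians and their Maslov classes. The backward Liouville flow then brings the Lagrangian into the uncompleted manifold.

(iv) By (ii), we may use $|\bx|^2$. Exact Lagrangians persist under small deformations of the Liouville form, by Moser's argument.
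\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Abo} M. Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).
\bibitem{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).
\bibitem{dA} P. L. del \'Angel, C. Doran, J. Iyer, M. Kerr, J. Lewis, S. M\"uller-Stach, and D. Patel, \emph{Specialization of cycles and the $K$-theory elevator}, Commun. Number Theory Phys. 13 (2019).
\bibitem{BFL} A. Bartels, F. T. Farrell, and W. L\"uck, \emph{The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem{BLR} A. Bartels, W. L\"uck, and H. Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008).
\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).
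\bibitem{BD} C. Brav and T. Dyckerhoff, \emph{Relative Calabi--Yau structures}, Compos. Math. 155 (2019).
\bibitem{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.
\bibitem{DeK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem{DT} S. Donaldson and R. Thomas, \emph{Gauge theory in higher dimensions}, in The geometric universe, Oxford Univ. Press, 1998.
\bibitem{DoK} C. Doran and M. Kerr, \emph{Algebraic $K$-theory of toric hypersurfaces}, Commun. Number Theory Phys. 5 (2011).
\bibitem{DHZ} J. Dupont, R. Hain, and S. Zucker, \emph{Regulators and characteristic classes of flat bundles}, CRM Proc. Lecture Notes 24, 2000.
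\bibitem{EGH} Y. Eliashberg, A. Givental, and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000).
\bibitem{FFW} J. E. Forn\ae ss, F. Forstneri\v c, and E. F. Wold, \emph{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan}, in Advancements in complex analysis, Springer, 2020.
\bibitem{GS22} B. Gammage and V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).
\bibitem{GS23} B. Gammage and V. Shende, \emph{Homological mirror symmetry at large volume}, Tunis. J. Math. 5 (2023).
\bibitem{Gan} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312; \emph{Cyclic homology, $S^1$-equivariant Floer cohomology, and Calabi--Yau structures}, Geom. Topol. 27 (2023).
\bibitem{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, and N. Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.
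\bibitem{GPS2} S. Ganatra, J. Pardon, and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem{GPS3} S. Ganatra, J. Pardon, and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem{GP} S. Ganatra and D. Pomerleano, \emph{Symplectic cohomology rings of affine varieties in the topological limit}, Geom. Funct. Anal. 30 (2020).
\bibitem{GTZ} S. Garoufalidis, D. Thurston, and C. Zickert, \emph{The complex volume of $SL(n,\C)$-representations of $3$-manifolds}, Duke Math. J. 164 (2015).
\bibitem{Gil} H. Gillet, \emph{Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math. 40 (1981).
\bibitem{GGK} M. Green, P. Griffiths, and M. Kerr, \emph{N\'eron models and limits of Abel--Jacobi mappings}, Compos. Math. 146 (2010).
\bibitem{HLP} D. Halpern-Leistner and A. Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. 159 (2023).
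\bibitem{Han0} S. Haney, \emph{Cusped hyperbolic Lagrangians as mirrors to lines in three-space}, arXiv:2402.03296.
\bibitem{Han} S. Haney, \emph{Open enumerative mirror symmetry for lines in the mirror quintic}, arXiv preprint, 2024.
\bibitem{Jan88} U. Jannsen, \emph{Deligne homology, Hodge-$\mathcal D$-conjecture, and motives}, in Beilinson's conjectures on special values of $L$-functions, Academic Press, 1988.
\bibitem{Jan90} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.
\bibitem{LW} G. Laporte and J. Walcher, \emph{Monodromy of an inhomogeneous Picard--Fuchs equation}, SIGMA 8 (2012).
\bibitem{Li} Y. Li, \emph{Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres}, arXiv:1907.09257.
\bibitem{Lie} M. Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).
\bibitem{LoW} E. L\o w and E. F. Wold, \emph{Polynomial convexity and totally real manifolds}, Complex Var. Elliptic Equ. 54 (2009).
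\bibitem{MR} C. Maclachlan and A. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Springer, 2003.
\bibitem{MW} D. Morrison and J. Walcher, \emph{D-branes and normal functions}, Adv. Theor. Math. Phys. 13 (2009).
\bibitem{NY} W. Neumann and J. Yang, \emph{Bloch invariants of hyperbolic $3$-manifolds}, Duke Math. J. 96 (1999).
\bibitem{PSW} R. Pandharipande, J. Solomon, and J. Walcher, \emph{Disk enumeration on the quintic $3$-fold}, J. Amer. Math. Soc. 21 (2008).
\bibitem{Rag} M. S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semi-simple Lie groups}, Amer. J. Math. 87 (1965).
\bibitem{SVW} A. Schwarz, V. Vologodsky, and J. Walcher, \emph{Integrality of framing and geometric origin of $2$-functions}, arXiv preprint, 2017.
\bibitem{She} V. Shende, \emph{Toric mirror symmetry revisited}, arXiv:2103.05386.
\bibitem{Sto} E. L. Stout, \emph{Polynomial convexity}, Birkh\"auser, 2007.
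\bibitem{Syl} Z. Sylvan, \emph{Orlov and Viterbo functors in partially wrapped Fukaya categories}, arXiv:1908.02317.
\bibitem{Voi} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Univ. Press, 2003.
\bibitem{Wal12} J. Walcher, \emph{On the arithmetic of D-brane superpotentials. Lines and conics on the mirror quintic}, Commun. Number Theory Phys. 6 (2012).
\bibitem{Wal18} J. Walcher, \emph{Arithmetic of A- and B-branes}, lecture on joint work with H. Jockers and D. Morrison, Schloss Ringberg, 2018.
\bibitem{Weg} C. Wegner, \emph{The Farrell--Jones conjecture for virtually solvable groups}, J. Topol. 8 (2015).
\bibitem{Wit} E. Witten, \emph{Chern--Simons gauge theory as a string theory}, in The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{Zho} P. Zhou, \emph{Lagrangian skeleta of hypersurfaces in $(\C^*)^n$}, Selecta Math. 26 (2020).

\end{thebibliography}
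\end{document}
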